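\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}

\title{Majority dynamics on trees of even degree:\\ every positive bias leads to consensus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give each vertex of the infinite $k$-regular tree an independent opinion $\pm1$ with mean $\theta$. Let the vertices repeatedly adopt the majority opinion among their neighbors, tossing a fair coin at ties. Kanoria and Montanari proved that the threshold $\theta_*(k)$ for convergence to the all-$(+1)$ state decays faster than every power of $k$. Their simulations suggested that it vanishes when $k$ is even.

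We prove that $\theta_*(k)=0$ for every even $k\ge4$. The proof also covers zero-temperature Glauber dynamics, where the case $k=4$ was conjectured by Morris. It rests on a rigidity theorem for approximate fixed points of the nonbacktracking majority recursion. For large odd $k$ we obtain the explicit bound $\theta_*(k)\le k^{-(\log\log k)/10}$.
\end{abstract}

\section{Introduction}

\subsection{The majority process}

Let $\T_k$ be the infinite $k$-regular tree, $V$ its vertex set, and $\partial v$ the set of neighbors of $v$. At time $t$ the vertex $v$ carries a spin $\sigma_v(t)\in\{-1,+1\}$ and feels the field
\[
h_v(t)=\sum_{x\in\partial v}\sigma_x(t).
\]
To \emph{update} $v$ is to replace its spin by the sign of its field, or by a fair coin toss if the field is zero. We consider two schedules. In the \emph{majority process}, all vertices are updated simultaneously at times $1,2,\dots$, the update at time $t+1$ using $h_v(t)$. In \emph{zero-temperature Glauber dynamics}, each vertex is updated at the rings of its own rate-one Poisson clock.

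Under $\PP_\theta$ the initial spins are independent with mean $\theta$. The \emph{consensus threshold} of the majority process is
\[
\theta_*(k)=\inf\Big\{\theta:\ \PP_\theta\big(\lim_{t\to\infty}\sigma_v(t)=+1\text{ for all }v\big)=1\Big\}.
\]
We write $\theta_*^{\rm Gl}(k)$ for the same quantity under Glauber dynamics. Both dynamics are monotone in the initial configuration and symmetric under a global spin flip, so both thresholds lie in $[0,1]$.

Kanoria and Montanari \cite{KM} proved that $\theta_*(k)=O(k^{-B})$ for every $B$. They also gave computable lower bounds, which are positive for $k=3,5,7$. For $k=4$ and $k=6$ their simulations gave a threshold indistinguishable from zero, and they left the explanation of this parity effect as an open problem. We determine the threshold for all even $k\ge 4$, and improve the upper bound for large odd $k$.

\subsection{Preliminary remarks}\label{sec:prelim}

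When $k$ is even, an update can be performed as follows: \emph{ignore one uniformly chosen neighbor, and take the majority of the other $k-1$.} If $|h_v|\ge2$, the result is $\sign h_v$. If $h_v=0$, the result is opposite to the ignored spin, and so is a fair coin toss.

We always use this construction for even $k$. The choices of ignored neighbors, together with the clock rings in the Glauber case, form the \emph{environment}. Given the environment, $\sigma_v(t)$ is almost surely an increasing function of finitely many initial spins. This function is also \emph{odd}, meaning that $f(-\omega)=-f(\omega)$.

Put $p_t(\theta)=\PP_\theta(\sigma_v(t)=-1)$. The next lemma reduces consensus to an estimate at a single time. It is a version, for all $k\ge4$, of \cite[Lemma 1.2]{KM}, and we prove it in Appendix~\ref{app}.

\begin{lemma}\label{lem:local}
For each $k\ge4$ there is $\delta>0$ such that the following holds for both dynamics. Suppose that $p_{t_0}(\theta)<\delta$ for some $t_0$.
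\begin{enumerate}
\item[(i)] We have $p_t(\theta)\le e^{-(t-t_0)/4}$ for $t\ge t_0$, and almost surely every spin converges to $+1$.
\item[(ii)] On a uniformly random $k$-regular graph with $n$ vertices and the same initial bias, all spins equal $+1$ from time $5\log n$ on, with probability tending to $1$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\subsection{Organization of the paper}

Section~\ref{sec:results} contains the statements, and Section~\ref{sec:related} places them in the literature. Even degrees are treated in Section~\ref{sec:even} and odd degrees in Section~\ref{sec:odd}. These two sections can be read independently.

\section{Results}\label{sec:results}

There are three results:
\begin{enumerate}
\item[(i)] the value of the threshold for even degree (Theorem~\ref{thm:even});
\item[(ii)] the rigidity theorem on which it rests (Theorem~\ref{thm:rigid});
\item[(iii)] an explicit upper bound for odd degree (Theorem~\ref{thm:odd}).
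\end{enumerate}

\subsection{Even degree}

\begin{theorem}\label{thm:even}
For every even $k\ge4$,
\[
\theta_*(k)=\theta_*^{\rm Gl}(k)=0.
\]
More precisely, fix $\theta>0$ and either dynamics. Then $p_t(\theta)\le C(k,\theta)e^{-t/4}$, and almost surely every spin converges to $+1$. On a uniformly random $k$-regular graph with $n$ vertices, all spins equal $+1$ from time $5\log n$ on, with probability tending to $1$.
\end{theorem}

The range of degrees cannot be extended to $k=2$. There both dynamics are voter models, and $\EE_\theta\sigma_v(t)=\theta$ for all $t$. Our proof gives no explicit bound on $C(k,\theta)$.

\subsection{Rigidity of the nonbacktracking recursion}

Let $\sP_\theta$ be the product measure with mean $\theta$ on configurations $\omega\in\{\pm1\}^V$. Let $\omega^{w,\pm}$ be $\omega$ with the coordinate $w$ set to $\pm1$. For a $\{\pm1\}$-valued function $f$ of finitely many coordinates, define the influences
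\[
\iota_w(f)=\sP_\theta\big(f(\omega^{w,+})\ne f(\omega^{w,-})\big),\qquad I(f)=\sum_{w\in V}\iota_w(f).
\]
The \emph{inputs} of a directed edge $v\to u$ are the $k-1$ edges $x\to v$ with $x\ne u$. We write $e'\prec e$ when $e'$ is an input of $e$.

\begin{definition}
Let $k$ be even. A \emph{message system} $G$ assigns to every directed edge $e$ of $\T_k$ an increasing, odd function $G_e:\{\pm1\}^V\to\{\pm1\}$ of finitely many coordinates. At bias $\theta$, its \emph{influence} and \emph{defect} at $e$ are
\[
I(e)=I(G_e),\qquad \ve(e)=\sP_\theta\big(G_e\ne\maj(G_{e'}:e'\prec e)\big).
\]
A random message system is \emph{invariant} if its law is preserved by the automorphisms of $\T_k$, acting on edges and coordinates simultaneously. We write $\bE$ for expectation over the system.
\end{definition}

\begin{theorem}\label{thm:rigid}
Let $k\ge4$ be even and $\theta_1>0$. Let $G^n$ be invariant random message systems, considered at biases $\theta_n\in[\theta_1,1/2]$. If
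\[
\sup_n\bE\, I^n(e)<\infty\qquad\text{and}\qquad \bE\,\ve^n(e)\to0,
\]
then $\bE\,\sP_{\theta_n}(G^n_e=-1)\to0$.
\end{theorem}

\subsection{Odd degree}

\begin{theorem}\label{thm:odd}
For all sufficiently large odd $k$,
\[
\theta_*(k)\le k^{-(\log\log k)/10}.
\]
\end{theorem}

Theorems~\ref{thm:even} and~\ref{thm:odd} together strengthen the upper bound of \cite{KM} for both parities. The odd case is not settled, however. We do not expect Theorem~\ref{thm:odd} to be sharp, and we do not decide whether $\theta_*(k)>0$ for odd $k\ge9$.

\section{Related work}\label{sec:related}

The closest earlier work is \cite{KM}, where the superpolynomial bound is derived from a Gaussian description of the first $T$ steps, with $T$ fixed and $k\to\infty$. We borrow from that paper the reduction in Lemma~\ref{lem:local}, the device of driving a subtree by the trajectory of its parent, and the picture of a small bias growing by a power of $k$ at each step. Mossel, Neeman and Tamuz \cite{MNT} transferred the bound of \cite{KM} to expanders of large girth. Goel and Sah \cite{GS} recently carried out a Gaussian analysis of a bounded number of steps on Erd\H os--R\'enyi graphs whose average degree is a power of the number of vertices. Such large-degree arguments do not give the threshold at a fixed $k$.

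Zero-temperature Glauber dynamics has a parallel history. Howard \cite{How} proved that $\theta_*^{\rm Gl}(3)>0$, and the work of Caputo and Martinelli \cite{CM} gives $\theta^{\rm Gl}_*(k)\to0$. Morris \cite{Mor} proved the analogous limit for $\mathbb Z^d$ as $d\to\infty$. The statement $\theta_*^{\rm Gl}(4)=0$ is known as Morris' conjecture and is posed as an open problem in \cite[Appendix B]{QED}. Damron and Sen \cite{DS} record the expectation that the threshold vanishes for all even $k\ge4$. For phase ordering at positive temperature, see \cite{LS}. The tie-breaking rule matters: if a vertex keeps its spin at a tie, a fixed positive bias need not produce unanimity on random $4$-regular graphs \cite{BCOTT}.

Several of our tools are classical. The energy function goes back to Goles and Olivos \cite{GO}, and its use on infinite graphs to Nanda, Newman and Stein \cite{NNS}; see also \cite{BCOTT}. The nonbacktracking recursion is the zero-temperature cavity equation of \cite{MP}. The reduction of an even majority with random ties to an odd majority is folklore. Influences were applied to majority dynamics in \cite{MNT}. Damron and Sen \cite{DS} exploited a generic choice of bias to control the effect of one initial spin when $k=3$. We also choose the bias generically, and then apply Friedgut's junta theorem \cite{Fri}.

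\section{Even degree: Proofs of Theorems \ref{thm:rigid} and \ref{thm:even}}\label{sec:even}

\subsection{Notation and standard facts}

Throughout this section $k\ge4$ is even and $\theta\in[0,1/2]$. We write $\sP$ and $\sE$ for probability and expectation under $\sP_\theta$. Let $f$ be an increasing $\{\pm1\}$-valued function of finitely many coordinates. We use the following facts; see \cite[Chapters 8 and 10]{OD}.

\begin{enumerate}
\item[(F1)] \emph{Russo's formula}: $\frac{d}{d\theta}\sE f=I(f)$.
\item[(F2)] If $f$ is odd, then $\sE f\ge\theta$ (Moore and Shannon \cite{MS}). Indeed, $\sE f=0$ at $\theta=0$. The Efron--Stein inequality gives $I(f)\ge(1-(\sE f)^2)/(1-\theta^2)$, and (F1) lets us integrate this.
\item[(F3)] $\sum_w\iota_w(f)^2\le2$. This is Bessel's inequality, since $\operatorname{Cov}(f,\omega_w)=(1-\theta^2)\iota_w(f)$.
\item[(F4)] Resampling the coordinates in a set $J$ changes $f$ with probability at most $\sum_{w\in J}\iota_w(f)$.
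\item[(F5)] For every event $B$ and every $w$, $\sP(\omega^{w,+}\in B)+\sP(\omega^{w,-}\in B)\le4\sP(B)$.
\item[(F6)] \emph{Friedgut's theorem} \cite{Fri}, \cite[Section 10.3]{OD}: for all $M,\alpha>0$ there is a number $J_*(M,\alpha)$, independent of $f$ and of $\theta\in[0,1/2]$, with the following property. If $I(f)\le M$, then $f$ agrees with a $\{\pm1\}$-valued function of at most $J_*$ coordinates, except on an event of probability at most $\alpha$.
\end{enumerate}

Deleting an edge $e=(v\to u)$ splits the tree in two. Vertices in the component of $u$ are \emph{in front of} $e$, and the others are \emph{behind} $e$. For a message system $G$, put
\[
\chi_w(e)=\one\{G_e(\omega^{w,+})\ne G_e(\omega^{w,-})\},\qquad\iota_w(e)=\sE\chi_w(e).
\]

Given vertices $v$ and $w$, orient the $k$ edges at $v$ toward $w$. If $v\ne w$, one of them leaves $v$ and the other $k-1$ are its inputs. If $v=w$, all of them enter $v$. Let $\In_w(v)$ be the sum of $\chi_w$ over the entering edges. Let $\Out_w(v)$ be $\chi_w$ of the leaving edge, with $\Out_w(w)=0$. Finally, set
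\[
\Delta(v)=\sup_{w\in V}\sE\,|\In_w(v)-\Out_w(v)|,\qquad \ve(v)=\sum_{u\in\partial v}\ve(v\to u).
\]

\subsection{Theorem \ref{thm:rigid}: Basic intuition}

This subsection is informal. If each $G_e$ depended only on the coordinates behind $e$, the inputs of an edge would be independent. A majority of independent biased bits is more biased than they are, so the only fixed point would be $+1$. The task is therefore to rule out dependence on a coordinate $w$ in front of $e$.

A message can react to $w$ only if one of its inputs does. Thus the influence of $w$, followed along edges that point toward $w$, can never be created. By invariance it cannot be destroyed either. So whenever $G_e$ reacts to $w$, so does every message on the path from $e$ to $w$, and the $k-2$ side inputs are exactly tied at every step. But the side inputs have positive mean and are only weakly affected by any few coordinates. They cannot all be tied on an event determined by few coordinates.

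\subsection{Theorem \ref{thm:rigid}: The actual proof}

We begin with the conservation of influence.

\begin{lemma}\label{lem:cons}
Under the hypotheses of Theorem~\ref{thm:rigid}, $\bE\Delta^n(v)\to0$.
\end{lemma}

\begin{proof}
We omit the index $n$, and let $K$ be a bound for $\bE I(e)$. If the majority equation for the leaving edge holds at both $\omega^{w,+}$ and $\omega^{w,-}$, then $\Out_w(v)\le\In_w(v)$. Put $d_w=\sE[\In_w(v)-\Out_w(v)]$. By (F5),
\begin{equation}\label{eq:abs}
\sE|\In_w(v)-\Out_w(v)|=d_w+2\sE\big(\Out_w(v)-\In_w(v)\big)_+\le d_w+8\ve(v).
\end{equation}

Fix $\eta\in(0,1)$. Let $\mathcal N_\eta$ be the set of $w$ such that $\iota_w(e)>\eta$ for at least one of the $2k$ directed edges at $v$. By (F3) and the definition of $K$,
\begin{equation}\label{eq:N}
|\mathcal N_\eta|\le 4k\eta^{-2},\qquad\int_0^1\bE|\mathcal N_\eta|\,d\eta\le2kK.
\end{equation}

The number $d_w$ is a signed sum of $k$ influences. Let $d_w'$ be the same sum with each influence $\iota$ replaced by $(\iota-\eta)_+$. Then $d_w\le d_w'+k\eta$, and $d'_w=0$ for $w\notin\mathcal N_\eta$. Moreover,
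\[
\sum_wd_w'=\sum_{x\in\partial v}\big[\Psi(x\to v)-\Psi(v\to x)\big],\qquad\text{where }\ \Psi(e)=\sum_{w\text{ in front of }e}(\iota_w(e)-\eta)_+ .
\]
By invariance, $\bE\Psi(e)$ is the same finite number for every $e$. Hence $\bE\sum_wd'_w=0$.

For $w\notin\mathcal N_\eta$, the left side of \eqref{eq:abs} is at most $k\eta$. Summing \eqref{eq:abs} over $w\in\mathcal N_\eta$ therefore gives
\[
\Delta(v)\le k\eta+\sum_wd_w'+|\mathcal N_\eta|\,\big(k\eta+8\ve(v)\big).
\]
Taking expectations,
\[
\bE\Delta(v)\le k\eta+k\eta\,\bE|\mathcal N_\eta|+32k^2\eta^{-2}\,\bE\ve(e).
\]
Given $a\in(0,1)$, the integral bound in \eqref{eq:N} provides, for each $n$, some $\eta\in[a^2,a]$ with $\eta\,\bE|\mathcal N_\eta|\le2kK/\log(1/a)$. Thus
\[
\limsup_n\bE\Delta^n(v)\le ka+2k^2K/\log(1/a).
\]
Now let $a\to0$.
\end{proof}

The next two lemmas concern a \emph{deterministic} sequence of message systems $G^n$, at biases $\theta_n\in[\theta_1,1/2]$, such that for every edge $e$ and vertex $v$,
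\begin{equation}\label{eq:hyp}
\sup_nI^n(e)<\infty,\qquad\ve^n(e)\to0,\qquad\Delta^n(v)\to0.
\end{equation}

\begin{lemma}\label{lem:front}
Assume \eqref{eq:hyp}. Then $\sup\{\iota^n_w(e):w\text{ in front of }e\}\to0$ for every $e$.
\end{lemma}

\begin{proof}
Suppose not. Along a subsequence there are then $\eta>0$ and vertices $w=w_n$ in front of $e$ such that the event $A=\{\chi_w(e)=1\}$ has probability at least $\eta$. Put
\[
\alpha=\eta\theta_1/16,\qquad J_*=J_*\big(\sup_nI^n(e),\alpha\big),
\]
and fix $L$ with $\eta\theta_1L(k-2)>8J_*$. Write $e=(v_0\to v_1)$, and let $v_0,v_1,v_2,\dots$ be the path to $w$. Every vertex at which we use \eqref{eq:hyp} below lies within distance $L+1$ of $v_0$. The $o(1)$ terms are therefore uniform over the possible paths.

\emph{Step 1: the side inputs are tied on $A$.} Discard an event of probability $o(1)$. We may then assume that $\In_w=\Out_w$ at all vertices within distance $L$ of $v_0$. By (F5), we may also assume that the majority equations for edges leaving these vertices hold at both $\omega^{w,+}$ and $\omega^{w,-}$.

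On $A$ we have $\In_w(v_1)\ge1$, so $\In_w(v_1)=\Out_w(v_1)=1$. In particular $v_1\ne w$ and $\In_w(v_2)\ge1$. Continuing in this way, we find $v_i\ne w$ and $\In_w(v_i)=\Out_w(v_i)=1$ for $1\le i\le L$. Since $\sP(A)\ge\eta$, the path does extend to $v_{L+1}$ for large $n$.

Thus, when $\omega_w$ is flipped, the message on $v_i\to v_{i+1}$ changes, and exactly one of its inputs changes, namely $v_{i-1}\to v_i$. The other $k-2$ inputs must sum to zero. Let $Y$ be the set of all these side inputs for $1\le i\le L$, so that $|Y|=L(k-2)$, and put $Z=\sum_{y\in Y}G_y$. What we have just shown, together with (F2), gives
\begin{equation}\label{eq:tie}
\sE[\one_AZ]=o(1),\qquad \sE Z\ge\theta_1|Y|.
\end{equation}

\emph{Step 2: no coordinate has much influence on $Z$.} We claim that, uniformly in $x\in V$,
\begin{equation}\label{eq:two}
\sum_{y\in Y}\iota_x(y)\le2+o(1).
\end{equation}
The subtrees behind the edges of $Y$ are disjoint, so $x$ lies behind at most one of these edges. That edge contributes at most $1$.

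For the other edges, consider $\sum_{i=1}^L[\In_x(v_i)-\Out_x(v_i)]$. Edges inside the segment $\{v_1,\dots,v_L\}$ cancel. What remains is the sum of $\chi_x$ over the edges that enter the segment and have $x$ in front, minus $\chi_x$ of at most one leaving edge. So the edges of $Y$ that have $x$ in front contribute at most $1+\sum_{i=1}^L\Delta(v_i)$. This proves \eqref{eq:two}.

\emph{Step 3: $A$ is nearly determined by few coordinates.} By (F6), $G_e$ agrees outside probability $\alpha$ with a function $\tilde G$ of a set $J$ of at most $J_*$ coordinates. The event $\tilde A=\{\tilde G(\omega^{w,+})\ne\tilde G(\omega^{w,-})\}$ depends only on $J$, and $\sP(A\triangle\tilde A)\le4\alpha$ by (F5).

Let $\omega'$ be $\omega$ with the coordinates in $J$ resampled. Then $Z(\omega')$ is independent of $\tilde A$. By (F4) and \eqref{eq:two}, $\sE|Z(\omega)-Z(\omega')|\le4J_*+o(1)$. Therefore
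\begin{align*}
\sE[\one_AZ]&\ge\sP(\tilde A)\,\sE Z-4J_*-4\alpha|Y|-o(1)\\
&\ge\big((\eta-4\alpha)\theta_1-4\alpha\big)|Y|-4J_*-o(1)
\ \ge\ \tfrac12\eta\theta_1|Y|-4J_*-o(1).
\end{align*}
By the choice of $L$, this contradicts \eqref{eq:tie}.
\end{proof}

\begin{lemma}\label{lem:one}
Assume \eqref{eq:hyp}. Then $\sP(G_e^n=+1)\to1$ for every $e$.
\end{lemma}

\begin{proof}
We first show that resampling all coordinates in front of $e$ changes $G^n_e$ with probability $o(1)$. Given $\alpha>0$, take $\tilde G$ and $J$ from (F6). Resample the front coordinates in $J$ first. By (F4) and Lemma~\ref{lem:front}, this changes $G_e^n$ with probability $o(1)$. Resampling the remaining front coordinates does not change $\tilde G$, so it changes $G_e^n$ with probability at most $2\alpha$. Since $\alpha$ is arbitrary, the claim follows.

Now fix $e$, and apply this to each input $e'\prec e$, with independent resamplings. The subtrees behind the inputs are disjoint. Hence the $k-1$ variables $G^n_{e'}$ coincide, outside probability $o(1)$, with independent variables having the same marginals.

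Let $q=\inf_e\liminf_n\sP(G_e^n=+1)$. By (F2), $q\ge(1+\theta_1)/2$. Since $\ve^n(e)\to0$ for every $e$, the approximate independence gives
\[
q\ge\PP\big(\mathrm{Binomial}(k-1,q)\ge k/2\big).
\]
As $k-1\ge3$, the right side is strictly larger than $q$ when $1/2<q<1$. So $q=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Suppose the conclusion fails. Then there is $c>0$ such that, along a subsequence, $G^n$ satisfies $\sP(G_e^n=-1)\ge c$ with probability at least $c$.

Enumerate the directed edges as $e_1,e_2,\dots$, let $v_j$ be the tail of $e_j$, and let $K=\sup_n\bE I^n(e)$. By Markov's inequality, with probability at least $1-c/4$ we have $I^n(e_j)\le2^{j+2}K/c$ for all $j$. By Lemma~\ref{lem:cons} and Markov's inequality, there are numbers $a_n\to0$ such that
\[
\sum_j2^{-j}\big(\ve^n(e_j)+\Delta^n(v_j)\big)\le a_n
\]
with probability at least $1-c/4$.

For each $n$ in the subsequence, choose a realization of $G^n$ with all three properties. These realizations satisfy \eqref{eq:hyp} and contradict Lemma~\ref{lem:one}.
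\end{proof}

\subsection{From the dynamics to messages: Proof of Theorem \ref{thm:even}}

Call an update of $v$ \emph{strict} if the field it uses is nonzero and opposite in sign to the reference spin. For Glauber dynamics, the reference spin is the spin of $v$ just before the update. For the update at time $t+1\ge2$ of the majority process, it is $\sigma_v(t-1)$.

\begin{lemma}\label{lem:energy}
For every $\theta$, the expected total number of strict updates of $v$ is finite.
\end{lemma}

\begin{proof}
For the majority process, let $u\in\partial v$ and put $E_t=\EE_\theta|h_v(t)|=k\,\EE_\theta[\sigma_v(t+1)\sigma_u(t)]$. Exchanging $u$ and $v$ shows that $\EE_\theta[\sigma_v(t-1)h_v(t)]=E_{t-1}$. Hence
\[
E_t-E_{t-1}=\EE_\theta\big[|h_v(t)|-\sigma_v(t-1)h_v(t)\big]\ge\PP_\theta\big(\sigma_v(t-1)h_v(t)<0\big).
\]
For Glauber dynamics, the same symmetry gives
\[
\frac d{dt}\EE_\theta[\sigma_vh_v]=2\,\EE_\theta\big[|h_v|-\sigma_vh_v\big]\ge\PP_\theta(\sigma_vh_v<0).
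\]
Both energies are at most $k$ in absolute value, so summing or integrating over $t$ finishes the proof.
\end{proof}

For a configuration $\sigma$, define the recursive majorities
\[
g^0_{v\to u}=\sigma_v,\qquad g_e^{s+1}=\maj(g^s_{e'}:e'\prec e).
\]
Fix an edge $\{v,u\}$, and put $z_s=g^s_{v\to u}$ for even $s$ and $z_s=g^s_{u\to v}$ for odd $s$. Let $\mathcal B_R$ be the set of configurations for which
\[
z_s\ne z_{s+1}=z_{s+2}\quad\text{for some }0\le s\le R-2.
\]
The next lemma uses the fact that the environment can make the dynamics compute these recursive majorities.

\begin{lemma}\label{lem:steer}
For all $R$ and $\theta$, $\PP_\theta(\sigma(t)\in\mathcal B_R)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $W$ be the set of vertices within distance $R$ of $\{v,u\}$. Put $\pi(v)=u$ and $\pi(u)=v$. For every other $x$, let $\pi(x)$ be the neighbor of $x$ toward this edge. We define an event $\mathcal S$ in the environment after time $t$.

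For the majority process, $\mathcal S$ says that every $x\in W$ ignores $\pi(x)$ in each of the next $R$ rounds. For Glauber dynamics, $\mathcal S$ says that the updates in $W$ during $(t,t+1]$ form $R$ consecutive rounds of the following kind. In round $s$, each $x\in W$ whose distance from $v$ has the parity of $s$ is updated once and ignores $\pi(x)$, and no other vertex of $W$ is updated. In both cases $\mathcal S$ is independent of $\sigma(t)$, and its probability $c_R>0$ does not depend on $t$.

Assume that $\mathcal S$ occurs. By induction on $s$, a vertex $x$ that is updated in round $s$ and lies within distance $R-s$ of $\{v,u\}$ receives the spin $g^s_{x\to\pi(x)}$, computed from $\sigma(t)$.

Consider the update in round $s+2$ of $v$ (for even $s$) or of $u$ (for odd $s$). Its reference spin is $z_s$, the other endpoint has spin $z_{s+1}$, and the remaining $k-1$ neighbors have majority $z_{s+2}$. If $z_s\ne z_{s+1}=z_{s+2}$, this update is strict. Therefore
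\[
c_R\,\PP_\theta(\sigma(t)\in\mathcal B_R)\le\PP_\theta(u\text{ or }v\text{ has a strict update after time }t).
\]
The right side tends to $0$ by Lemma~\ref{lem:energy}.
\end{proof}

Outside $\mathcal B_R$, the indicator $\one\{z_s\ne z_{s+1}\}$ is nondecreasing for $0\le s\le R-1$. This has two consequences. First, $z_s\ne z_{s+2}$ holds exactly when the indicator changes between $s$ and $s+1$, which happens at most once. Second, $z_s=z_{s+1}=+1$ forces $z_0=+1$.

Evaluate all messages on $\sigma(t)$, and write $b_{t,R}(\theta)=\PP_\theta(\sigma(t)\in\mathcal B_R)$. Since the law of $\sigma(t)$ is invariant under automorphisms, the two consequences give
\begin{gather}
\sum_{s=0}^{R-2}\PP_\theta(g_e^s\ne g_e^{s+2})\le1+R\,b_{t,R}(\theta),\label{eq:once}\\
p_t(\theta)\le\PP_\theta(g^s_e=-1)+\PP_\theta(g_e^{s+1}=-1)+b_{t,R}(\theta)\qquad(0\le s\le R-1).\label{eq:back}
\end{gather}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
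By monotonicity it suffices to treat a bias $\theta_0\in(0,1/2]$. Let $\langle\cdot\rangle$ denote the average over $\theta\in[\theta_0/2,\theta_0]$, and let $n\ge2$. By Lemma~\ref{lem:steer} and dominated convergence, there is a time $t_n$ with $\langle b_{t_n,n}\rangle\le1/n$. By \eqref{eq:once}, there is then an $s=s_n\le n-2$ such that, at time $t_n$,
\[
\big\langle\PP_\theta(g_e^s\ne g_e^{s+2})+b_{t_n,n}(\theta)\big\rangle\le\frac3{n-1}.
\]

Choose one of the two sides of the bipartition of $\T_k$ by an independent fair coin. Define $G_e^n=g_e^s$ if the tail of $e$ lies on the chosen side, and $G^n_e=g_e^{s+1}$ otherwise. Given the environment and the coin, we regard $G_e^n$ as a function of the initial configuration. By Section~\ref{sec:prelim}, $G^n$ is an invariant random message system, and its law does not depend on $\theta$.

The majority of the inputs of $e$ is $g_e^{s+2}$ in the first case and $g_e^{s+1}$ in the second. Hence
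\[
\bE\ve^n(e)=\tfrac12\PP_\theta(g^s_e\ne g_e^{s+2}).
\]
Also $\sE G^n_e\in[0,1]$ for $\theta\ge0$, so (F1) gives $\langle\bE I^n(e)\rangle\le2/\theta_0$. Averaging the sum of the two normalized quantities, we find $\theta_n\in[\theta_0/2,\theta_0]$ at which
\[
\bE I^n(e)\le\frac4{\theta_0},\qquad\bE\ve^n(e)+b_{t_n,n}(\theta_n)\le\frac6{n-1}.
\]

Theorem~\ref{thm:rigid} now shows that
\[
\PP_{\theta_n}(g_e^s=-1)+\PP_{\theta_n}(g_e^{s+1}=-1)=2\,\bE\,\sP_{\theta_n}(G_e^n=-1)\longrightarrow0.
\]
By monotonicity and \eqref{eq:back}, $p_{t_n}(\theta_0)\le p_{t_n}(\theta_n)\to0$. All assertions of the theorem now follow from Lemma~\ref{lem:local}.
\end{proof}

\section{Odd degree: Proof of Theorem \ref{thm:odd}}\label{sec:odd}

\subsection{Notation and preliminaries}

In this section $k$ is odd and large, so there are no ties. The letters $c,C$ denote positive absolute constants, and we put $T=\lfloor\frac13\log\log k\rfloor$. Initial spins are unbiased unless stated otherwise.

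As in \cite{KM}, consider the rooted tree in which every vertex has $k-1$ children. For a sequence $u\in\{\pm1\}^{\mathbb N}$, let $X^u(t)$ be the spin of the root at time $t$ when $u(r)$ plays the role of the spin of its parent at time $r$. We write $X^\pm$ for the constant inputs.

The spin $X^u(t)$ is an increasing function of $u(0),\dots,u(t-1)$ and of the initial spins at depth at most $t$. The trajectory of any child is $X^u$ for its own subtree, with $u$ the trajectory of its parent.

Let $\tilde X^u(t)$ be the value obtained after resampling the initial spins at depth exactly $t$, and set
\[
\gamma_t=\min_u\PP\big(X^u(t)\ne\tilde X^u(t)\big).
\]
Thus $\gamma_0=1/2$. The plan is to show that $\gamma_t\ge k^{-1/4}$ for $t\le T$, and then that under this condition a small bias grows by a factor $k^{1/3}$ at each step.

Let $\mu_t$ be the law of the vector
\[
Y=\big(X^+(0),\dots,X^+(t),\tilde X^+(t)\big),
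\]
whose coordinates we index by $0,\dots,t,*$. The first lemma says that the constant input breaks the spin-flip symmetry only slightly.

\begin{lemma}\label{lem:sym}
For $t\le T$, put $a=2^{t+1}k^{-1/2}$. Then $\PP(X^+(t)=-1)\ge\frac12-a\ge\frac14$, and for all $y\in\{\pm1\}^{t+2}$,
\[
|\mu_t(y)-\mu_t(-y)|\le4a\sqrt{\mu_t(y)+\mu_t(-y)}.
\]
\end{lemma}

\begin{proof}
We use induction on $t$, the case $t=0$ being trivial. Let $\nu$ be the law of the corresponding vector at a vertex $o$ of the full tree $\T_k$, where the spins at distance $t$ from $o$ are resampled. This law is symmetric under $y\mapsto-y$.

Call a neighbor of $o$ \emph{stubborn} if, in its subtree, $X^-(0),\dots,X^-(t-1)$ and $\tilde X^-(t-1)$ all equal $+1$. The $k$ events that the neighbors are stubborn are independent and have a common probability $\rho$. By Harris' inequality, symmetry and the induction hypothesis, $\rho\ge4^{-(t+1)}$.

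A stubborn neighbor has spin $+1$ up to time $t-1$ in both copies, whatever $o$ does. So, conditionally on a given neighbor being stubborn, the vector at $o$ has law $\mu_t$. For a set $E$ of vectors, the covariance of the indicator of $E$ with each of the $k$ stubbornness indicators is therefore $\rho(\mu_t(E)-\nu(E))$. Bessel's inequality gives $k\rho(\mu_t(E)-\nu(E))^2\le\nu(E)$, and so
\[
|\mu_t(E)-\nu(E)|\le a\sqrt{\nu(E)}.
\]

Taking $E=\{y:y(t)=-1\}$ proves the first claim. Taking singletons gives
\[
|\mu_t(y)-\mu_t(-y)|\le2a\sqrt{\nu(y)},\qquad\sqrt{\nu(y)}\le\sqrt{\mu_t(y)}+a.
\]
Put $m=\mu_t(y)+\mu_t(-y)$. If $\sqrt m\ge a$, these two bounds prove the second claim. Otherwise $|\mu_t(y)-\mu_t(-y)|\le m\le a\sqrt m$.
\end{proof}

\subsection{Sensitivity to the deepest layer}

\begin{lemma}\label{lem:gamma}
For all $t\le T$ we have $\gamma_t\ge k^{-1/4}$.
\end{lemma}

\begin{proof}
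We show that if $t<T$ and $\gamma_t\ge k^{-1/4}$, then
\begin{equation}\label{eq:rec}
\gamma_{t+1}\ge\sqrt{\gamma_t}\,\exp(-C_016^t)
\end{equation}
for an absolute constant $C_0\ge1$. Since $16^T\le(\log k)^{0.93}$, induction then gives $\gamma_t\ge\exp(-C_016^t)\ge k^{-1/4}$ for all $t\le T$.

Let $Y_1,\dots,Y_{k-1}$ be the independent copies of $Y$ defined by the subtrees of the children of the root. Put $S=\sum_iY_i$. Suppose that the root starts at $+1$ and that
\begin{equation}\label{eq:pass}
S(r)\ge2\quad(0\le r\le t),\qquad S(*)\le-2.
\end{equation}
Then, for every input $u$, induction on time shows that the root stays at $+1$ through time $t+1$, while $\tilde X^u(t+1)=-1$. So $\gamma_{t+1}$ is at least half the probability of \eqref{eq:pass}.

Let $y$ range over the $Q=2^{t+1}$ vectors with $y(*)=-1$, and let $y_0$ be the constant one. Put $m_y=\mu_t(y)+\mu_t(-y)$. Let $n_y$ be the number of indices $i$ with $Y_i=\pm y$. Let $D_y$ be the number with $Y_i=y$ minus the number with $Y_i=-y$. Then
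\[
S(*)=-\sum_yD_y,\qquad S(r)-S(*)=2\sum_{y:\,y(r)=+1}D_y.
\]

Call $y$ \emph{heavy} if $m_y\ge\gamma_t/(2Q)$. By Harris' inequality, $m_{y_0}\ge1/(2Q)$, so $y_0$ is heavy. Also $\PP(Y(r)\ne Y(*))\ge\gamma_t/2$ for every $r\le t$. For $r=t$ this holds by definition. For $r<t$ it holds because $Y(t)$ and $Y(*)$ are exchangeable given $Y(r)$. Hence for every $r\le t$ there is a heavy $y$ with $y(r)=+1$.

Note that $Q\le\log k$. By the inequalities of Markov and Chebyshev, with probability at least $1/2$ we have
\[
n_y\le4Qkm_y\ \text{ for all }y,\qquad n_y\ge km_y/2\ \text{ for all heavy }y.
\]
Condition on such values of $(n_y)$. The $D_y$ are then independent, and $D_y$ is a sum of $n_y$ independent signs with mean $\beta_y=(\mu_t(y)-\mu_t(-y))/m_y$. By Lemma~\ref{lem:sym}, $n_y\beta_y^2\le B:=64Q^3$. If $n_y\ge4B$, then $|\beta_y|\le1/2$, and Stirling's formula gives
\begin{equation}\label{eq:bin}
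\PP(D_y=d)\ge c\,n_y^{-1/2}\exp\big(-C(d^2/n_y+B)\big)\qquad(|d|\le n_y,\ d\equiv n_y\bmod2).
\end{equation}

Require that $\sqrt{n_y}\le D_y\le2\sqrt{n_y}$ for every $y\ne y_0$ with $n_y\ge4B$. By \eqref{eq:bin}, this has probability at least $e^{-CQB}$. The other $y\ne y_0$ have $|D_y|<4B$. Put $\ell=\sqrt{k\gamma_t/(4Q)}$, which exceeds every fixed power of $\log k$ for large $k$. Heavy vectors have $n_y\ge\ell^2$, so under our requirement
\[
S(r)-S(*)\ge2\ell-8QB\ge\ell\quad(r\le t),\qquad\Big|\sum_{y\ne y_0}D_y\Big|\le2Q\sqrt k.
\]

It remains to choose $D_{y_0}$ so that $2-\ell\le S(*)\le-2$, which implies \eqref{eq:pass}. At least $\ell/3$ values of the right parity achieve this, and they all have absolute value at most $3Q\sqrt k$. Since $k/(4Q)\le n_{y_0}\le k$, the bound \eqref{eq:bin} gives each of them probability at least $k^{-1/2}e^{-CQ^3}$. Altogether, \eqref{eq:pass} has probability at least $\sqrt{\gamma_t}\,e^{-CQ^4}$. This proves \eqref{eq:rec}.
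\end{proof}

\subsection{Amplification of the bias}

The \emph{log-odds} of an event of probability $q$ is $\log(q/(1-q))$.

\begin{lemma}\label{lem:amp}
Let $N$ be a sum of independent Bernoulli variables with parameters $q_i\in(0,1)$, and put $\Sigma=\sum_iq_i(1-q_i)$. Let $b$ be an integer with $0<\PP(N\ge b)<1$. If the log-odds of every variable is raised by at least $\lambda\in[0,1]$, then the log-odds of $\{N\ge b\}$ rises by at least $c\lambda\sqrt\Sigma$.
\end{lemma}

\begin{proof}
By monotonicity we may raise every log-odds by exactly $\lambda$. The derivative in $\lambda$ of the log-odds of $\{N\ge b\}$ is $\EE[N'-N'']$. Here $N'$ and $N''$ are independent copies of the tilted sum, conditioned on $\{N\ge b\}$ and on $\{N<b\}$ respectively.

For $\lambda\le1$ the tilted sum has variance at least $\Sigma/e$. By the standard anticoncentration bound for Bernoulli sums, its atoms are at most $C/\sqrt\Sigma$. One of the two conditioning events has probability at least $1/2$. So $N'-N''$ is a positive integer-valued variable with atoms at most $2C/\sqrt\Sigma$, and its mean is at least $c\sqrt\Sigma$.
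\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Put $\theta=k^{-T/3}$, which is at most $k^{-(\log\log k)/10}$ for large $k$. We work on the rooted tree with the constant input $-1$. We compare the unbiased initialization with the one in which only the spins at depth $T$ have bias $\theta$.

Let $\mathcal F$ be generated by the spins at depth less than $T$. For a vertex $v$ at depth $T-j$, put $\xi_v=\sigma_v(j)$. If $j\ge1$, the trajectories of $v$ and of its parent up to time $j-1$ are $\mathcal F$-measurable. Hence, given $\mathcal F$, the variable $\xi_v$ is a threshold function of the variables $\xi_x$ at the children $x$ of $v$. These are conditionally independent, since they depend on disjoint sets of spins at depth $T$.

Let $q_v$ be the conditional probability that $\xi_v=+1$ in the unbiased case, and put $\Sigma_v=\sum_xq_x(1-q_x)$, the sum being over the children of $v$. Replace the trajectory of $v$ by any fixed input $u$. The terms of $\Sigma_v$ then become independent and identically distributed, with mean at least $\gamma_{j-1}/2\ge k^{-1/4}/2$. By Chernoff's bound, their sum is at least $k^{3/4}/4$ except with probability $\exp(-ck^{3/4})$. There are at most $2^T$ relevant inputs and at most $k^T$ vertices of depth less than $T$. So with probability at least $1-1/k$, every such vertex has $\Sigma_v\ge k^{3/4}/4$.

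Assume that this event occurs. The bias raises the log-odds at depth $T$ by at least $\theta$. By Lemma~\ref{lem:amp} and induction, it raises the conditional log-odds of $\{\xi_v=+1\}$ at depth $T-j$ by at least $\min(1,\theta k^{j/3})$. At the root the increase is at least $1$, so the conditional probability $q$ of $\{X^-(T)=+1\}$ increases by at least $q(1-q)/e$.

Now $\EE[q(1-q)]\ge\gamma_T/2$. By Lemma~\ref{lem:sym} and symmetry, the unbiased mean of $X^-(T)$ is at least $-2^{T+2}k^{-1/2}$. By monotonicity, on the full tree with bias $\theta$ everywhere,
\[
\EE_\theta\sigma_v(T)\ge-2^{T+2}k^{-1/2}+\frac2e\Big(\frac{k^{-1/4}}2-\frac1k\Big)\ge\frac14k^{-1/4}.
\]

To finish, we use a theorem of Backhausz, Szegedy and Vir\'ag \cite{BSV}. In any square-integrable factor of an i.i.d.\ process on $\T_k$, values at distance $r$ have correlation at most $(r+1-2r/k)(k-1)^{-r/2}$. With $r=2$, this gives $\Var h_v(t)\le4k\Var\sigma_v(t)\le16kp_t$. If $\EE_\theta\sigma_v(t)\ge k^{-1/4}/4$, Chebyshev's inequality yields
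\[
p_{t+1}\le\frac{16kp_t}{(k\,\EE_\theta\sigma_v(t))^2}\le256k^{-1/2}p_t\le p_t/2.
\]
The same lower bound on the mean then holds at time $t+1$. Thus $p_t$ decays geometrically from time $T$ on, and consensus follows from the Borel--Cantelli lemma.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:local}}\label{app}

Put $\kappa=1/(2k)$. We first recall why there is $\delta'>0$ such that, with probability tending to $1$, every set of $s\le\delta'n$ vertices of a random $k$-regular graph spans at most $(1+\kappa)s$ edges. In the configuration model, a given set of size $s\le\delta' n$ spans at least $m=\lceil(1+\kappa)s\rceil$ edges with probability at most
\[
\binom{\binom{ks}2}{m}(kn-2m)^{-m}\le(C_ks/n)^{(1+\kappa)s}.
\]
Multiplying by $\binom ns\le(en/s)^s$ and summing over $s\le\delta'n$ gives $o(1)$ when $\delta'$ is small. The configuration model is simple with probability bounded away from zero, so the claim follows.

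Put $\delta=\delta'/k$. In such a graph, suppose that the set $A$ of vertices with spin $-1$ has $|A|\le\delta n$. Let $N_v=|\partial v\cap A|$ and $B=\{v:N_v\ge2\}$, so that $|A|+|B|\le k|A|$. Write $e(\cdot)$ for the number of edges spanned by a set. Then
\[
\sum_{v\in B}N_v\le e(A\cup B)+e(A\cap B)\le(1+\kappa)(|A|+|B|).
\]
It follows that $\sum_v(N_v-1)_+\le\frac32|A|$. Since $k\ge4$, an update of $v$ produces $-1$ with probability $r_v\le(N_v-1)_+/2$. Thus
\begin{equation}\label{eq:contract}
\sum_vr_v\le\tfrac34|A|.
\end{equation}

At a fixed time $t$, the spin of a vertex is determined by a bounded neighborhood, up to an event of arbitrarily small probability. Random regular graphs converge locally to $\T_k$. By a second-moment estimate, $|A_t|/n$ and $n^{-1}\sum_vr_v(t)$ therefore converge in probability to the tree quantities $p_t$ and $\EE_\theta r_v(t)$. So \eqref{eq:contract} shows that, on the tree, $p_t<\delta$ implies $\EE_\theta r_v(t)\le\frac34p_t$.

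For the majority process, $p_{t+1}=\EE_\theta r_v(t)$. For Glauber dynamics, $\frac d{dt}p_t=\EE_\theta r_v(t)-p_t$. In both cases $p_t\le e^{-(t-t_0)/4}p_{t_0}$ for $t\ge t_0$. The expected number of updates of $v$ that produce $-1$ is then finite, while $v$ is updated infinitely often. This proves (i).

For (ii), fix $\eta\in(0,1)$ and use (i) to choose $t_1$ with $p_{t_1}<\eta\delta$. With probability tending to $1$, the graph has the property above and $|A_{t_1}|\le\eta\delta n$. By \eqref{eq:contract}, the process $e^{(t-t_1)/4}|A_t|$, stopped when $|A_t|$ exceeds $\delta n$, is a supermartingale. It is stopped with probability at most $\eta$. The probability that it is not stopped and $A_t\ne\emptyset$ is at most $ne^{-(t-t_1)/4}$, which is $o(1)$ at $t=\lfloor5\log n\rfloor$. The all-$(+1)$ state is absorbing and $\eta$ is arbitrary, so (ii) follows. \qed

\end{document}
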